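\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{xpl}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tmic}{\tau_{\mathrm{mic}}}
\newcommand{\tmac}{\tau_{\mathrm{mac}}}
\DeclareMathOperator*{\av}{Av}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Entropy dissipation for exclusion processes\\ and the heat equation on arbitrary networks}
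\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the speed of entropy dissipation of the symmetric exclusion process on every finite weighted graph and at every density. Up to universal constants, the time needed to halve the relative entropy of every initial law equals the time needed by the heat equation to halve the free energy of every density profile. The result allows arbitrary site capacities, and births and deaths at a common density on any set of sites. It therefore covers networks of finite capacity versions of the M/M/$\infty$ queue. In particular, exponential decay of entropy for one random walk passes to any number of excluding particles. No curvature, degree or volume growth condition is assumed. The main tool is a two particle inequality for the entropy produced by a particle among moving obstacles.
\end{abstract}

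\section{Introduction}

The customers of an M/M/$\infty$ queue do not interact. Chafa\"{\i} \cite{C} used this structure, together with convexity, to obtain binomial-Poisson entropic inequalities and the exponential decay of entropy along the queue. He proposed two further goals: to treat interacting birth and death processes, and to relate discrete processes to their scaling limits through quantitative functional inequalities. This article addresses both for the exclusion interaction. We show that on every network
\begin{equation}\label{eq:intro}
C^{-1}\tmac\leq\tmic\leq C\,\tmac ,
\end{equation}
where $C$ is a universal constant. Here $\tmic$ is the entropy halving time of the particle system, over all initial laws, and $\tmac$ is the free energy halving time of the linear heat equation solved by its mean.

For the variance, the reduction to one particle is Aldous' conjecture, proved by Caputo, Liggett and Richthammer \cite{CLR}. Inequality \eqref{eq:intro} is a counterpart for entropy, and it has to depend on the density. On an expander of bounded degree with $n$ vertices, for instance, $\tmic$ is of order $\log n$ for one particle and of order one at half filling. In \eqref{eq:intro} this dependence comes only from the constraint that profiles are bounded by one.

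Entropy decay for exclusion is well understood on the complete graph \cite{LY,GQ,BT} and on lattice boxes \cite{Y}. Bochner, coupling and mixing methods treat many interacting systems \cite{DPP,CDP,CMS}, under positive curvature or weak dependence. On general graphs, the available estimates for exclusion come from a comparison with the complete graph \cite{AK,HS,S,HKS}. They involve the mixing time or heat kernel bounds of the walk. They also go through the logarithmic Sobolev inequality, which costs a factor $\log(1/\rho)$ at density $\rho$. Salez \cite[Section 2.3]{S} asks how the logarithmic Sobolev constant and its modified version depend on the particle numbers on a general graph, and Bristiel and Caputo \cite{BC} raise related questions about one versus many particles. Our result settles the corresponding question for the entropy halving time of exclusion.

Following Morris \cite{M1,M2}, Oliveira \cite{O}, and Hermon and Pymar \cite{HP}, we reveal the particles one at a time, and we study the law of the next particle given the trajectories of the previous ones. The difficulty is that these trajectories act as obstacles. We bound the entropy produced in their presence by an expression involving only two solutions of the free heat equation. This bound comes from polarising Liggett's correlation inequality \cite{L}, and we exploit it with Rota's reverse martingale \cite{R}. The part of the entropy carried by bounded conditional densities is treated separately, with the octopus inequality of \cite{CLR}.

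We obtain exponential decay with a prefactor $2$. We do not prove the modified logarithmic Sobolev inequality for the particle system, which corresponds to the prefactor $1$. We also do not treat labelled particles.

\textbf{Outline of the rest of the article.} The introduction continues with the model, its heat equation and the entropy functionals. Section two concerns one particle among obstacles. Section three states and proves the main result, Theorem \ref{th:main}. Section four collects elementary convexity estimates.

\subsection{Exclusion networks}

Let $V$ be a finite set. Let $c_{xy}=c_{yx}\geq0$, with $c_{xx}=0$, be rates defining a connected graph on $V$. Each site $x$ has an integer capacity $K_x\geq1$ and a reservoir rate $d_x\geq0$. Put $n:=\sum_xK_x$. We consider the Markov process $(\eta_t)_{t\geq0}$ on $\prod_x\{0,\ldots,K_x\}$ in which
\begin{itemize}
\item a particle moves from $x$ to $y$ at rate $c_{xy}\,\eta(x)(K_y-\eta(y))$;
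\item a particle is born at $x$ at rate $d_x\,\rho\,(K_x-\eta(x))$;
\item a particle dies at $x$ at rate $d_x(1-\rho)\,\eta(x)$.
\end{itemize}
The network is \emph{open} if $d\not\equiv0$. Then $\rho\in(0,1)$ is a parameter, and the reversible law $\pi$ is the product of the binomial laws $\mathcal{B}(K_x,\rho)$. A single site with $K\to\infty$ and $K\rho$ fixed gives the M/M/$\infty$ queue.

The network is \emph{closed} if $d\equiv0$. In that case we assume $|V|\geq2$, fix the number $k\in\{1,\ldots,n-1\}$ of particles, and put $\rho:=k/n$. The reversible law $\pi$ is the above product conditioned on having $k$ particles. A closed network with $K\equiv1$ is called \emph{simple}. It is the usual symmetric exclusion process, and $\pi$ is uniform on the $k$-subsets of $V$.

By exchanging particles and holes, \emph{we always assume $\rho\leq1/2$}.

\subsection{The heat equation}

A \emph{profile} is a function $u:V\to[0,1]$, subject to $\sum_xK_xu(x)=k$ in the closed case. The profile $u_t(x):=\dE\,\eta_t(x)/K_x$ of the process solves
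\begin{equation}\label{eq:heat}
\partial_tu_t(x)=\sum_yc_{xy}K_y\,(u_t(y)-u_t(x))+d_x\,(\rho-u_t(x)).
\end{equation}
This equation is also the fluid limit of the network, when capacities are multiplied by a large factor and the rates $c_{xy}$ are divided by it. In the closed case it is the heat equation of a single random walk with rates $c_{xy}K_y$.

\subsection{Convex functionals}

Let $\Phi(y):=y\log y$. We use the $A$ and $B$ transforms of $\Phi$ from \cite{C}, in the form
$$
\bA(y\,|\,z):=y\log(y/z)-y+z
\quad\text{and}\quad
\bB(y,z):=(y-z)\log(y/z),
$$
both equal to $0$ at $(0,0)$. The entropy of a law $\nu$ and the free energy of a profile $u$ are
$$
H(\nu):=\sum_\eta\nu(\eta)\log\frac{\nu(\eta)}{\pi(\eta)}
\quad\text{and}\quad
\cF(u):=\sum_xK_x\,\bA(u(x)\,|\,\rho).
$$
Let $\nu_t$ be the law of $\eta_t$. Both $H(\nu_t)$ and $\cF(u_t)$ are non-increasing in $t$, and we define
\begin{align*}
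\tmic&:=\min\{t\geq0:\ H(\nu_t)\leq\tfrac12H(\nu_0)\text{ for every law }\nu_0\},\\
\tmac&:=\min\{t\geq0:\ \cF(u_t)\leq\tfrac12\cF(u_0)\text{ for every profile }u_0\}.
\end{align*}
For a simple network, $\cF(u)/k$ is the relative entropy of the probability vector $u/k$ with respect to the uniform law. Thus $\tmac$ is the entropy halving time of one random walk, over the initial laws whose atoms are at most $1/k$.

The symbols $\lesssim$ and $\asymp$ hide universal constants only. The symbol $\av$ denotes a uniform average.

\section{From two particles to entropy production among obstacles}\label{se:two}

In this section the network is simple. Attach to each pair $\{x,y\}$ a Poisson clock of rate $c_{xy}$, and exchange the contents of $x$ and $y$ when it rings. Let $\gamma_t(x)$ be the position at time $t$ of the initial content of $x$. Then $\gamma_t$ is a random permutation of $V$, and $\eta_t=\gamma_t\eta_0$ as sets.

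Each trajectory $t\mapsto\gamma_t(x)$ is a random walk with generator $\Delta\varphi(x):=\sum_yc_{xy}(\varphi(y)-\varphi(x))$. We denote its semi-group by $P_t$, its symmetric kernel by $p_t$, and its spectral gap by $\lambda$.

\begin{lem}[two point Lemma]\label{le:two}
For $x\neq z$ and $t\geq0$, the bilinear form
$$
\bN_t^{xz}(\varphi,\psi):=P_t\varphi(x)\,P_t\psi(z)-\dE\big[\varphi(\gamma_t^{-1}x)\,\psi(\gamma_t^{-1}z)\big]
$$
is symmetric and positive semi-definite. In particular, $\bN^{xz}_t=\bN_t^{zx}$.
\end{lem}

\begin{proof}
This is the usual proof of negative correlation, see \cite[Chap. VIII]{L}. Let $\Delta_2$ be the symmetric generator of $(\gamma_tx,\gamma_tz)$ on ordered pairs of distinct sites. As a function of $(t,x,z)$, the expectation above is annihilated by $\partial_t-\Delta_2$. A direct computation on the product gives
$$
(\partial_t-\Delta_2)\,\bN^{xz}_t(\varphi,\psi)=c_{xz}\,(P_t\varphi(x)-P_t\varphi(z))\,(P_t\psi(x)-P_t\psi(z)).
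$$
The right hand side is symmetric and positive semi-definite in $(\varphi,\psi)$, and $\bN_0=0$. The claim follows from Duhamel's formula.
\end{proof}

For a set $\xi\subsetneq V$ of obstacles, let $\cG_t^\xi:=\sigma(\gamma_s(w):w\in\xi,\ s\leq t)$.

\begin{thm}[entropy production among obstacles]\label{th:prod}
Let $g$ vanish on $\xi$ and be positive elsewhere. Put $\hat g_t(x):=\dE[g(\gamma_t^{-1}x)\,|\,\cG^\xi_t]$ and $u_t:=P_t\one_{V\setminus\xi}$. Then, for any $T\geq0$,
$$
\sum_x\Phi(g(x))-\dE\sum_x\Phi(\hat g_T(x))
\geq\frac12\int_0^T\sum_{\{x,z\}}c_{xz}\,\bB\big(P_sg(x)\,u_s(z),\ P_sg(z)\,u_s(x)\big)\,ds.
$$
\end{thm}

\begin{proof}
Construct $\gamma$ from two independent families of clocks. The first acts on the pairs which meet $\gamma_s\xi$, and the second on the other pairs. The trajectories of $\xi$ depend only on the first family, and they determine the rings of that family which act. Hence the values of $\hat g_s$ are permuted when an obstacle jumps. Between these jumps, $\hat g_s$ solves the heat equation of the graph induced on $V\setminus\gamma_s\xi$. Since $\hat g_s$ vanishes on $\gamma_s\xi$, the left hand side equals
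$$
\int_0^T\sum_{\{x,z\}}c_{xz}\,\dE\,\bB\big(\hat g_s(x)\one_{z\notin\gamma_s\xi},\ \hat g_s(z)\one_{x\notin\gamma_s\xi}\big)\,ds.
$$
Put $y:=P_sg(x)u_s(z)$, $y':=P_sg(z)u_s(x)$ and $e:=\bN_s^{xz}(g,\one_{V\setminus\xi})$. By Lemma \ref{le:two}, the two arguments of $\bB$ have means $y-e$ and $y'-e$, with the \emph{same} $e$. For $\varphi\geq0$ we have $\bN_s^{xz}(\varphi,\varphi)\leq P_s\varphi(x)P_s\varphi(z)$, so the Cauchy--Schwarz inequality gives $|e|\leq\sqrt{yy'}$. By Jensen's inequality and Lemma \ref{le:cvx}(1), the expectation is at least
$$
\bB(y-e,y'-e)\geq\bB\big(y+\sqrt{yy'},\,y'+\sqrt{yy'}\big)=\tfrac12\bB(y,y').\qedhere
$$
\end{proof}

We now express this bound in terms of the paths of a free walk. Fix $T>0$ and an integer $M\geq1$, and put $s_i:=iT/M$. Under $\dP_a$, let $Y_0,\ldots,Y_M$ be the positions at times $s_0,\ldots,s_M$ of a walk started from $a$. Under the stationary measure $\bP:=\sum_a\dP_a$, with integral $\bE$, the sequence
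$$
P_{s_i}\varphi(Y_i)=\bE[\varphi(Y_0)\,|\,Y_i,\ldots,Y_M]
$$
is a reverse martingale. For $\varphi\geq0$ and $\varphi^*:=\max_iP_{s_i}\varphi(Y_i)$, Doob's inequalities give
\begin{equation}\label{eq:doob}
\bP(\varphi^*>y)\leq\frac1y\sum_x\varphi(x)
\quad\text{and}\quad
\bE[(\varphi^*)^2]\leq4\sum_x\varphi(x)^2.
\end{equation}
For $m:V\to[0,1]$ and $b>0$, define the truncated entropy
$$
\Gamma_b(m):=\sum_xm(x)\min\{b,\ \log(1/m(x))\}.
$$

\begin{lem}[level crossings]\label{le:cross}
Let $S$ and $\xi$ be disjoint. Put $f_s:=P_s\one_S$, $v_s:=P_s\one_\xi$ and $m(x):=\dP(x\in\gamma_TS\,|\,\cG_T^\xi)$. Let $b\geq2$ and $e^{-b}\leq q_0\leq1/2$. Let $G_M$ be the event that, for some $l\leq M$,
$$
f_{s_l}(Y_l)\leq q_0/2\quad\text{and}\quad v_{s_i}(Y_i)\leq1/2\ \text{ for all }i\leq l.
$$
Then
$$
\dE\,\Gamma_b(m)\geq\frac1{16}\log\frac1{2q_0}\ \limsup_{M\to\infty}\sum_{a\in S}\dP_a(G_M)-|S|.
$$
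\end{lem}

\begin{proof}
Put $\kappa:=e^{-b}$ and apply Theorem \ref{th:prod} to $g=\one_S+\kappa\one_{V\setminus\xi}$. By conservation of mass, its left hand side is
$$
|S|\,\bA(1+\kappa\,|\,\kappa)-\dE\sum_x\bA(m(x)+\kappa\,|\,\kappa).
$$
We have $\bA(1+\kappa\,|\,\kappa)\leq b$ and $\bA(m+\kappa\,|\,\kappa)\geq m\log_+(m/\kappa)-m$. As $\sum_xm(x)=|S|$, this left hand side is at most $\dE\,\Gamma_b(m)+|S|$.

On the right hand side, with $r:=f_s/u_s$, the term $\bB$ equals
$$
\big(f_s(x)u_s(z)-f_s(z)u_s(x)\big)\int_{r(z)}^{r(x)}\frac{dq}{q+\kappa}.
$$
Put $w_s:=f_s-qu_s$. Keeping only $q\in[q_0,1/2]$, we obtain
\begin{equation}\label{eq:flux}
\dE\,\Gamma_b(m)+|S|\geq\frac14\int_{q_0}^{1/2}\mathcal{J}(q)\,\frac{dq}q,
\end{equation}
where
$$
\mathcal{J}(q):=\int_0^T\sum_{w_s(x)>0>w_s(z)}c_{xz}\big(w_s(x)u_s(z)+|w_s(z)|u_s(x)\big)\,ds.
$$

Fix $q\in[q_0,1/2]$ different from $|S|/(n-|\xi|)$. Each function $s\mapsto w_s(x)$ is analytic with a non-zero limit at infinity, so it has finitely many zeros in $[0,T]$. Away from them, put $\mu_s:=\Delta w_s^+-\partial_sw_s^+$. Since $\partial_sw_s=\Delta w_s$, we have
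$$
\mu_s(x)=\sum_zc_{xz}w_s^-(z)\ \text{ if }w_s(x)>0,
\qquad
\mu_s(x)=\sum_zc_{xz}w_s^+(z)\ \text{ if }w_s(x)<0.
$$
Thus $\mu_s\geq0$ and $\mathcal{J}(q)=\int_0^T\sum_xu_s(x)\mu_s(x)\,ds$.

The rest is an upcrossing argument. Put $W_i:=w^+_{s_i}(Y_i)$. Let $\chi_i$ be the indicator that, for some $l\geq i$, we have $f_{s_l}(Y_l)\leq q_0/2$ and $v_{s_j}(Y_j)\leq1/2$ for all $i\leq j\leq l$. If this holds with $l=i$, then $W_i=0$. Therefore $\chi_MW_M=0$ and $\chi_iW_i\leq\chi_{i+1}W_i$, which gives
$$
\chi_0W_0\leq\sum_{i<M}\chi_{i+1}(W_i-W_{i+1}).
$$
The variable $\chi_{i+1}$ is a function of $(Y_{i+1},\ldots,Y_M)$, and $\chi_{i+1}\leq2u_{s_{i+1}}(Y_{i+1})$. Moreover,
$$
\bE[W_i-W_{i+1}\,|\,Y_{i+1},\ldots,Y_M]=\int_{s_i}^{s_{i+1}}P_{s_{i+1}-s}\mu_s(Y_{i+1})\,ds\geq0.
$$
Since $W_0=(1-q)\one_S(Y_0)$ and $\chi_0=\one_{G_M}$, it follows that
$$
\frac12\sum_{a\in S}\dP_a(G_M)\leq2\sum_{i<M}\int_{s_i}^{s_{i+1}}\sum_xu_{s_{i+1}}(x)\,P_{s_{i+1}-s}\mu_s(x)\,ds.
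$$
The right hand side tends to $2\mathcal{J}(q)$ as $M\to\infty$. It remains to insert this in \eqref{eq:flux}.
\end{proof}

The event $G_M$ may be unlikely when the points of $S$ are close to obstacles. A preliminary period of stirring separates them, under the following condition on a single walk. Put $\theta:=1/100$. We say that \emph{small sets spread by time $T$} if
\begin{equation}\label{eq:spread}
\sum_x\big(P_T\one_S(x)-\sqrt\delta\,\big)_+\leq\theta|S|
\quad\text{whenever }\rho\leq\delta\leq10^{-3}\text{ and }|S|\leq\delta n.
\end{equation}
By convexity, this property persists at later times. Let $\cH^\xi$ be the $\sigma$-field generated by $\gamma_T$ and by the trajectories of $\xi$ during $[T,2T]$. From now on $b_0$ is a sufficiently large universal integer, and $c_0:=1/3200$.

\begin{thm}[dilution among obstacles]\label{th:dil}
Assume \eqref{eq:spread}. Let $b_0\leq b\leq1.05\log(1/\rho)$ and $\delta:=\max\{e^{-b},\rho\}$. There is a kernel $\cK_b\geq0$ on $V\times V$ with
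\begin{equation}\label{eq:kernel}
\sum_w\cK_b(x,w)\leq3\quad\text{and}\quad\cK_b(x,w)\leq9\rho^{1/4},
\end{equation}
such that the following holds. For all disjoint $S,\xi$ with $|S|\leq e^{-b}n$ and all $I\subset\xi$, the function $m(x):=\dP(x\in\gamma_{2T}S\,|\,\cH^\xi)$ satisfies
$$
\dE\,\Gamma_b(m)\geq c_0b\,\Big[\frac{|S|}2-12\,e^{b/10}\Big(\sqrt\delta\,|I|+\sum_{x\in S}\sum_{w\in\xi\setminus I}\cK_b(x,w)\Big)\Big].
$$
\end{thm}

\begin{proof}
Put $\alpha:=e^{-b/100}$, $\beta:=e^{-b/10}$ and $U:=S\cup\xi$. Since $\rho\leq\delta\leq e^{-b/1.05}$ and $b_0$ is large, we have $\delta\leq10^{-3}$, $2\sqrt\rho\leq\alpha$ and $12\sqrt\delta\leq\beta$. Condition \eqref{eq:spread} for singletons, with $\rho$ in place of $\delta$, gives
\begin{equation}\label{eq:point}
\sum_ap_T(x,a)\one_{p_T(x,a)>2\sqrt\rho}\leq2\theta\quad\text{for all }x.
\end{equation}
Conditionally on $\gamma_T$, we apply Lemma \ref{le:cross} during $[T,2T]$, to the sets $\gamma_TS$ and $\gamma_T\xi$, with $q_0=4\alpha$. We have to bound $\dE\sum_{a\in\gamma_TS}\dP_a(G_M^c)$.

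\emph{Step 1: reduction to a linear functional.} Let $\sigma$ be the last index $i$ such that $p_{s_i}(Y_0,Y_i)>\alpha$. Define a random measure on $V$ by
$$
\zeta(w):=p_{s_\sigma}(Y_\sigma,w)+p_{s_{\sigma+1}}(Y_{\sigma+1},w)\quad\text{if }\sigma<M,
$$
and by $\zeta:=0$ if $\sigma=M$. It depends on neither $S$ nor $\xi$. By \eqref{eq:point}, $\dP_a(\sigma=M)\leq2\theta$.

Fix $\gamma_T$ and $a\in\gamma_TS$, and put $f_s=P_s\one_{\gamma_TS}$ and $v_s=P_s\one_{\gamma_T\xi}$. Consider the event
$$
\{\sigma<M,\ \zeta(\gamma_TU\setminus\{a\})\leq\alpha^2\}.
$$
On it, we have $f_{s_l}(Y_l)\leq2\alpha$ and $v_{s_l}(Y_l)\leq1/2$ for $l=\sigma+1$.

Under $\dP_a$, the conditional probability of $\{Y_i=x\}$ given $Y_{i+1},\ldots,Y_M$ is
$$
p_{s_i}(a,x)\,p_{T/M}(x,Y_{i+1})/p_{s_{i+1}}(a,Y_{i+1}).
$$
Hence $v_{s_i}(Y_i)/p_{s_i}(a,Y_i)$ is a non-negative reverse supermartingale, which dominates $v_{s_i}(Y_i)$. The index $\sigma$ is a reverse stopping time. The event above is determined at that time, and on it the supermartingale is at most $\alpha$ at $\sigma$. The conditional probability that it exceeds $1/2$ at some $i\leq\sigma$ is then at most $2\alpha$. Therefore
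\begin{equation}\label{eq:step1}
\dP_a(G_M^c)\leq2\theta+2\alpha+\dP_a\big(\zeta(\gamma_TU\setminus\{a\})>\alpha^2\big).
\end{equation}

\emph{Step 2: regular paths.} Put $\bar f:=P_T\one_S$ and $\bar g:=P_T\one_U$. Define the measure
$$
R(w):=p_T(Y_0,w)+\sum_z\zeta(z)p_T(z,w),
$$
whose mass is at most $3$. Call the path $Y$ \emph{regular} if $R(U)\leq\beta$, and put $Q(a,w):=\dE_a[\zeta(w);\,Y\text{ regular}]$. Then $\sum_wQ(a,w)\bar g(w)\leq\beta$, and $Q(a,\cdot)=0$ unless $\bar g(a)\leq\beta$. Since $\zeta(w)\leq2(\one_{\{w\}})^*$, the second inequality in \eqref{eq:doob} gives $\sum_aQ(a,w)^2\leq16$. Now
$$
\dE\sum_{a\in\gamma_TS}\dE_a\big[\zeta(\gamma_TU\setminus\{a\});\,Y\text{ regular}\big]
=\sum_{a\neq w}Q(a,w)\big(\bar f(a)\bar g(w)-\bN_T^{aw}(\one_S,\one_U)\big).
$$
The product terms contribute at most $\beta|S|$. For the other terms, Lemma \ref{le:two} gives
$$
\bN_T^{aw}(\one_S,\one_U)^2\leq\bar f(a)\bar f(w)\,\bN_T^{aw}(\one_U,\one_U).
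$$
As $|\gamma_TU|$ is constant, $\sum_{w\neq a}\bN_T^{aw}(\one_U,\one_U)=\mathrm{Var}(\one_{a\in\gamma_TU})\leq\bar g(a)$. By the Cauchy--Schwarz inequality, first in $w$ and then in $a$, these terms contribute at most
$$
\sqrt\beta\sum_a\Big(\bar f(a)\sum_wQ(a,w)^2\bar f(w)\Big)^{1/2}\leq4\sqrt\beta\,|S|.
$$
By Markov's inequality, regular paths contribute at most $5\sqrt\beta\,\alpha^{-2}|S|=5e^{-0.03b}|S|$ to the expected sum over $a\in\gamma_TS$ of the last term of \eqref{eq:step1}.

\emph{Step 3: irregular paths.} Their contribution is at most $\bar\bP(R(U)>\beta)$, where $\bar\bP:=\sum_a\bar f(a)\dP_a$. Put $\varphi_0:=(\bar f-\sqrt\delta)_+$, so that $\sum_x\varphi_0(x)\leq\theta|S|$ by \eqref{eq:spread}. From $\bar f\leq\sqrt\delta+\varphi_0$ and \eqref{eq:doob} we get, for $\varphi\geq0$,
$$
\bar\bP(\varphi^*>y)\leq\theta|S|+\frac{\sqrt\delta}y\sum_x\varphi(x).
$$
For any set $E$ we have $R(E)\leq3(P_T\one_E)^*$. In particular $R(S)>\beta/2$ implies $\varphi_0^*>\sqrt\delta$. Consequently,
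$$
\bar\bP(R(S)>\beta/2)\leq2\theta|S|
\quad\text{and}\quad
\bar\bP(R(I)>\beta/4)\leq\theta|S|+12\sqrt\delta\,|I|/\beta.
$$
For the remaining obstacles, define
$$
\cK^M(x,w):=\sum_ap_T(x,a)\one_{p_T(x,a)\leq2\sqrt\rho}\ \dE_a[R(w)].
$$
By \eqref{eq:point} and Markov's inequality,
$$
\bar\bP(R(\xi\setminus I)>\beta/4)\leq2\theta|S|+\frac4\beta\sum_{x\in S}\sum_{w\in\xi\setminus I}\cK^M(x,w).
$$
The rows of $\cK^M$ sum to at most $3$. Also, \eqref{eq:doob} gives $\bE[R(w)^2]\leq36$, so that $\cK^M(x,w)\leq6(2\sqrt\rho)^{1/2}$ by the Cauchy--Schwarz inequality. Thus $\cK^M$ satisfies \eqref{eq:kernel}. It does not depend on $S,\xi,I$, and we let $\cK_b$ be a subsequential limit as $M\to\infty$.

Since $7\theta+2\alpha+5e^{-0.03b}\leq1/4$, the three steps give
$$
\dE\limsup_{M\to\infty}\sum_{a\in\gamma_TS}\dP_a(G_M)\geq\frac34|S|-\frac{12}\beta\Big(\sqrt\delta\,|I|+\sum_{x\in S}\sum_{w\in\xi\setminus I}\cK_b(x,w)\Big).
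$$
Finally, $\frac1{16}\log\frac1{8\alpha}\geq c_0b\geq4$ for $b_0$ large, and Lemma \ref{le:cross} gives the result.
\end{proof}

\section{Entropies along the exclusion process}

\begin{thm}[entropy dissipation]\label{th:main}
There is a universal constant $C$ such that, for every open or closed exclusion network with $\rho\leq1/2$,
$$
C^{-1}\tmac\leq\tmic\leq C\,\tmac.
$$
In particular, $H(\nu_t)\leq2^{1-t/(C\tmac)}H(\nu_0)$ for every initial law $\nu_0$ and every $t\geq0$.
\end{thm}

\begin{cor}[one particle controls all particles]\label{co:one}
Consider a closed network. Suppose that the relative entropy of a single walk is multiplied by at most $e^{-at}$ in time $t$, that is, the walk satisfies a modified logarithmic Sobolev inequality with constant $a$. Then, for a universal $c>0$, any number of particles and any initial law,
$$
H(\nu_t)\leq2e^{-cat}H(\nu_0).
$$
Moreover, as a function of the number of particles, $\tmic(k')\lesssim\tmic(k)$ for $k\leq k'\leq n/2$.
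\end{cor}

\begin{proof}
The time $\tmac$ is the entropy halving time of the walk over the initial laws bounded by $K_x/k$ at each $x$. It is at most $(\log2)/a$, and it is non-increasing in $k$.
\end{proof}

The main step towards Theorem \ref{th:main} is the following criterion.

\begin{thm}[spreading criterion]\label{th:crit}
There are universal constants $\Lambda,c>0$ with the following property. If a simple network satisfies \eqref{eq:spread} and $\lambda T\geq\Lambda$, then $H(\nu_{2T})\leq(1-c)H(\nu_0)$ for every $\nu_0$.
\end{thm}

\subsection{Revealing the particles one at a time}

In this subsection and the next, the network is simple. By continuity, we may assume that all laws have full support. Let $\eta^{xy}$ be $\eta$ with the contents of $x$ and $y$ exchanged. For $F=d\nu/d\pi$, put
$$
D_{xy}:=\dE_\pi\Big[\big(\sqrt{F(\eta)}-\sqrt{F(\eta^{xy})}\,\big)^2\Big]
\quad\text{and}\quad
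\cD(\nu):=\frac1n\sum_{x,y}D_{xy}.
$$
We use the following consequence of the octopus inequality of \cite{CLR}. It is \cite[Proposition 3]{HKS} after a change of time scale, and it refines an argument of \cite{AK}. For all $s\geq0$,
\begin{equation}\label{eq:oct}
\sum_{x,y}p_s(x,y)D_{xy}\leq s\sum_{x,y}c_{xy}D_{xy}.
\end{equation}

\begin{lem}[Hellinger smoothing]\label{le:hell}
For all $t>0$, we have $\cD(\nu_t)\leq4H(\nu_0)/(\lambda t)$.
\end{lem}

\begin{proof}
Fix $z\in V$ and let $\psi_x(\eta):=\sqrt{F(\eta^{zx})}$, viewed in $\mathrm{L}^2(\pi)$. Among any three sites, two have the same content. Hence the signed sum of the six permutations of three sites annihilates $\sqrt F$. Taking the scalar product with $\sqrt F$ gives
$$
\|\psi_x-\psi_y\|^2=\tfrac12(D_{xy}+D_{zx}+D_{zy})\quad\text{for }x\neq y,
$$
the case $z\in\{x,y\}$ being immediate. The spectral gap, applied to each coordinate of $x\mapsto\psi_x$, gives
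$$
\sum_{x,y}p_s(x,y)\|\psi_x-\psi_y\|^2\geq\frac{1-e^{-\lambda s}}n\sum_{x,y}\|\psi_x-\psi_y\|^2.
$$
We average over $z$ and use $p_s(x,x)\geq1/n$, to get
$$
\frac12\sum_{x,y}p_s(x,y)D_{xy}+\Big(1-\frac1n\Big)\cD(\nu)\geq(1-e^{-\lambda s})\Big(\frac32-\frac1n\Big)\cD(\nu).
$$
With $e^{-\lambda s}=1/6$ and \eqref{eq:oct}, this yields $\lambda\cD(\nu)\leq4\sum_{x,y}c_{xy}D_{xy}$. Let $F_t:=d\nu_t/d\pi$. Since $\bB(y,y')\geq4(\sqrt y-\sqrt{y'})^2$,
$$
-\partial_tH(\nu_t)=\frac14\sum_{x,y}c_{xy}\,\dE_\pi\bB(F_t(\eta),F_t(\eta^{xy}))\geq\frac\lambda4\,\cD(\nu_t).
$$
Finally, $\cD$ is convex and invariant under permutations of $V$, so $\cD(\nu_t)$ is non-increasing. Integration in time gives the result.
\end{proof}

Let $Z_1,\ldots,Z_k$ be the particles of $\eta\sim\nu$ in uniformly random order, and let $\xi_j:=\{Z_1,\ldots,Z_j\}$. For $|\xi|=j<k$, define
$$
g(x\,|\,\xi):=(n-j)\,\dP(Z_{j+1}=x\,|\,\xi_j=\xi)
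\quad\text{and}\quad
h_j:=\dE\av_{x\notin\xi_j}\bA\big(g(x\,|\,\xi_j)\,\big|\,1\big).
$$
Thus $g(\cdot\,|\,\xi)$ is a density for the uniform law on $V\setminus\xi$, and $h_j=\dE\log g(Z_{j+1}\,|\,\xi_j)$. The chain rule for entropy and the definitions give
\begin{equation}\label{eq:chain}
H(\nu)=\sum_{j<k}h_j,\qquad g(x\,|\,\xi_j)\leq\frac n{k-j},\qquad h_0=\frac{\cF(u)}k,
\end{equation}
where $u$ is the profile of $\nu$. The monotonicity of $h_j$ is known in much greater generality, see \cite{CGM}. We need it with its remainder term.

\begin{lem}[increments]\label{le:inc}
For $1\leq j<k$, with the average taken over ordered pairs of distinct sites outside $\xi_{j-1}$,
\begin{equation}\label{eq:pair}
\dE\av_{w\neq x}\ g(w\,|\,\xi_{j-1})\,\bA\big(g(x\,|\,\xi_{j-1}\cup\{w\})\,\big|\,g(x\,|\,\xi_{j-1})\big)\leq h_j-h_{j-1}.
\end{equation}
For $0\leq j<k$,
\begin{equation}\label{eq:hj}
\dE\av_{x\notin\xi_j}\big(\sqrt{g(x\,|\,\xi_j)}-1\big)^2\leq\cD(\nu)/k.
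\end{equation}
\end{lem}

\begin{proof}
The pairs $(\xi_{j-1},Z_{j+1})$ and $(\xi_{j-1},Z_j)$ have the same law. The left hand side of \eqref{eq:pair} is therefore
$$
h_j-h_{j-1}-1+\dE\av_{w\neq x}g(w\,|\,\xi_{j-1})\,g(x\,|\,\xi_{j-1}).
$$
The last average is at most $1$, because $g$ has mean $1$ and $g^2$ has mean at least $1$.

For \eqref{eq:hj}, let $\bar F(\xi)$ be the average of $F(\eta)$ over $\eta\supset\xi$. Then $g(x\,|\,\xi)=\bar F(\xi\cup\{x\})/\bar F(\xi)$. The left hand side is the uniform average over $(\xi,x)$ of $(\bar F(\xi\cup\{x\})^{1/2}-\bar F(\xi)^{1/2})^2$. Now $\bar F(\xi\cup\{x\})$ and $\bar F(\xi)$ are the averages of $F(\eta)$ and $F(\eta^{xy})$ over $\eta\supset\xi\cup\{x\}$ and $y\notin\xi$. By joint convexity, the left hand side is at most
$$
\frac1{k(n-j)}\,\dE_\pi\sum_{x\in\eta,\,y\notin\eta}\big(\sqrt{F(\eta)}-\sqrt{F(\eta^{xy})}\,\big)^2=\frac{n\,\cD(\nu)}{2k(n-j)}\leq\frac{\cD(\nu)}k.\qedhere
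$$
\end{proof}

\subsection{Proof of the spreading criterion}

\begin{proof}[Proof of Theorem \ref{th:crit}]
Put $H:=H(\nu_0)$. The symbols $g,\xi_j,h_j$ refer to $\nu_0$, and $g',\xi'_j,h'_j$ refer to $\nu_{2T}$. We couple them by $\xi_j'=\gamma_{2T}\xi_j$, with $\gamma$ independent of $(Z_1,\ldots,Z_k)$.

\emph{Step 1: reduction to large conditional densities.} By \eqref{eq:chain}, \eqref{eq:hj}, and Lemmas \ref{le:hell} and \ref{le:cvx}(2),
\begin{equation}\label{eq:crude}
h_j'\lesssim\Big(1+\log\frac n{k-j}\Big)\frac H{k\Lambda}.
\end{equation}
Summing over $j$ gives $H(\nu_{2T})\lesssim\log(1/\rho)H/\Lambda$. Since $\Lambda$ is chosen last, we may assume that $\rho\leq\rho_0$ for a small universal $\rho_0$.

Let $J$ be the largest $j$ such that $k-j\geq\rho^{0.05}k$. As $h_j$ is non-decreasing, we have
\begin{equation}\label{eq:J}
kh_J\leq\rho^{-0.05}H,\qquad\text{and}\qquad g(\cdot\,|\,\xi_j)\leq\rho^{-1.05}\ \text{ for }j\leq J.
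\end{equation}
The sum of \eqref{eq:crude} over $j>J$ is $\lesssim\rho^{0.05}\log(1/\rho)H/\Lambda\lesssim H/\Lambda$.

Let $\Psi(y):=y\log_+(y/(2e^{b_0}))$, which is convex. Lemma \ref{le:cvx}(2) shows that $\bA(y\,|\,1)-\Psi(y)\lesssim(\sqrt y-1)^2$. Using \eqref{eq:hj} again, we find
\begin{equation}\label{eq:split}
H(\nu_{2T})\leq\sum_{j\leq J}\dE\av_{x\notin\xi_j'}\Psi\big(g'(x\,|\,\xi'_j)\big)+O(H/\Lambda).
\end{equation}

\emph{Step 2: contraction level by level.} Fix $j\leq J$, condition on $\xi_j=\xi$, and write $g$ for $g(\cdot\,|\,\xi)$. Given $\cH^\xi$ as well, the particle $\gamma_{2T}Z_{j+1}$ has density
$$
\hat g(x):=\dE[g(\gamma_{2T}^{-1}x)\,|\,\cH^\xi]
$$
on $V\setminus\xi_j'$. The function $g'(\cdot\,|\,\xi_j')$ is the conditional expectation of $\hat g$ given $\xi_j'$ alone. By Jensen's inequality, we may replace $g'$ by $\hat g$ in \eqref{eq:split}.

For the integers $b\in[b_0,1.05\log(1/\rho)]$, put
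$$
S_b:=\{x:e^b\leq g(x)<e^{b+1}\}
\quad\text{and}\quad
\omega_b:=\frac1{n-j}\sum_{x\in S_b}g(x).
$$
Then $|S_b|\leq e^{-b}n$. By \eqref{eq:J}, these sets cover $\{g\geq e^{b_0}\}$. Splitting $g$ accordingly gives $\hat g=\hat g_-+\sum_b\hat g_b$, with
$$
\hat g_-\leq e^{b_0}\quad\text{and}\quad e^bm_b\leq\hat g_b\leq e^{b+1}m_b,
$$
where $m_b$ is the function $m$ of Theorem \ref{th:dil} for the set $S_b$. Since $\sum_bb^{-2}\leq1/2$ and $\Psi(0)=\Psi(2\hat g_-)=0$, convexity gives
$$
\Psi(\hat g)\leq\sum_bb^{-2}\Psi(b^2\hat g_b)\leq\sum_b\hat g_b\,\big(b+1+2\log b-\min\{b,\log(1/m_b)\}\big).
$$
Hence
$$
\av_{x\notin\xi_j'}\Psi(\hat g(x))\leq\sum_b\Big((b+1+2\log b)\,\omega_b-\frac{e^b}{n-j}\Gamma_b(m_b)\Big).
$$
We apply Theorem \ref{th:dil} with
$$
I:=\{w\in\xi:\ g(w\,|\,\xi\setminus\{w\})\geq2\}.
$$
We have $e^b|S_b|/(n-j)\geq\omega_b/e$. For $b_0$ large we also have
$$
b+1+2\log b-\frac{c_0b}{2e}\leq\Big(1-\frac{c_0}6\Big)(b-1).
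$$
Moreover $\dE\sum_b(b-1)\omega_b\leq h_j$, by Lemma \ref{le:cvx}(2). Averaging over $\xi_j$, we obtain
\begin{equation}\label{eq:contr}
\dE\av_{x\notin\xi_j'}\Psi(\hat g(x))\leq\Big(1-\frac{c_0}6\Big)h_j+12c_0\sum_bb\,e^{b/10}\,(E_{j,b}+E'_{j,b}),
\end{equation}
where
$$
E_{j,b}:=e^b\max\{e^{-b},\rho\}^{1/2}\,\frac{\dE|I|}{n-j}
\quad\text{and}\quad
E'_{j,b}:=\frac{e^b}{n-j}\,\dE\sum_{x\in S_b}\sum_{w\in\xi_j\setminus I}\cK_b(x,w).
$$

\emph{Step 3: the cost of the obstacles.} Both error terms vanish for $j=0$, so let $j\geq1$. By exchangeability and Lemma \ref{le:cvx}(3),
$$
\dE|I|=j\,\dP\big(g(Z_j\,|\,\xi_{j-1})\geq2\big)\lesssim kh_{j-1}\leq kh_j.
$$
Since $e^b\max\{e^{-b},\rho\}^{1/2}\leq\rho^{-0.55}$, this gives $E_{j,b}\lesssim\rho^{0.45}h_j$.

On $S_b$ we have $g\geq e^b\geq4$. By exchangeability again,
$$
E'_{j,b}\leq j\,\dE\big[\cK_b(Z_{j+1},Z_j)\,;\ g(Z_j\,|\,\xi_{j-1})<2,\ g(Z_{j+1}\,|\,\xi_j)\geq4\big].
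$$
Given $\xi_{j-1}$, the pair $(Z_j,Z_{j+1})$ has density $g(w\,|\,\xi_{j-1})\,g(x\,|\,\xi_{j-1}\cup\{w\})$ on the pairs $(w,x)$ of distinct sites outside $\xi_{j-1}$. We use the bound $y\one_{y\geq4}\lesssim\bA(y\,|\,z)+\bA(z\,|\,1)$ of Lemma \ref{le:cvx}(3), with $y=g(x\,|\,\xi_{j-1}\cup\{w\})$ and $z=g(x\,|\,\xi_{j-1})$.

For the term $\bA(y\,|\,z)$, we use $\cK_b\leq9\rho^{1/4}$ and \eqref{eq:pair}. For the term $\bA(z\,|\,1)$, we use $g(w\,|\,\xi_{j-1})<2$ and $\sum_w\cK_b(x,w)\leq3$. This gives
$$
E'_{j,b}\lesssim k\rho^{1/4}(h_j-h_{j-1})+\rho\,h_{j-1}.
$$
The first term telescopes in $j$. By \eqref{eq:J}, it follows that
$$
\sum_{j\leq J}(E_{j,b}+E'_{j,b})\lesssim\rho^{0.2}H.
$$
Also $\sum_bb\,e^{b/10}\lesssim\rho^{-0.105}\log(1/\rho)$. Combining \eqref{eq:split} and \eqref{eq:contr}, we conclude that
$$
H(\nu_{2T})\leq\Big(1-\frac{c_0}6+O\big(\rho^{0.095}\log(1/\rho)\big)+O(1/\Lambda)\Big)H.
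$$
The implicit constants depend only on $b_0$. It remains to choose $\rho_0$ small and then $\Lambda$ large.
\end{proof}

\subsection{From the heat equation to the particle system and back}

\begin{lem}[entropy and free energy]\label{le:prof}
Consider any open or closed network. If a law $\nu$ has profile $u$, then $\cF(u)\leq H(\nu)$. Conversely, any profile $u$ with $\rho/2\leq u\leq3/4$ is the profile of a law $\nu$ with $H(\nu)\lesssim\cF(u)$.
\end{lem}

\begin{proof}
Replace each site $x$ by $K_x$ slots. Placing the particles of each site uniformly in its slots preserves $H$, and forgetting the slots does not increase it. We may thus assume that $K\equiv1$.

In the closed case, the first claim follows from \eqref{eq:chain} and the monotonicity of $h_j$. In the open case, it follows from the superadditivity of entropy relative to a product measure.

For the second claim, by Lemma \ref{le:cvx}(5), it is enough to find $\nu$ with profile $u$ such that
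\begin{equation}\label{eq:logit}
H(\nu)\leq\sum_x(u(x)-\rho)\big(\ell(u(x))-\ell(\rho)\big),\quad\text{where }\ell(y):=\log\frac y{1-y}.
\end{equation}
In the open case the product law has this property.

In the closed case, $u$ is in the relative interior of the convex hull of the configurations. It is therefore the mean of a law $\nu(\eta)\propto\exp\sum_{x\in\eta}\vartheta_x$. For $x\neq y$, put $q:=\nu(x,y\in\eta)$. Newton's inequalities for elementary symmetric functions give $q\leq u(x)u(y)$. If $u(x)\geq u(y)$, it follows that
$$
\vartheta_x-\vartheta_y=\log\frac{u(x)-q}{u(y)-q}\leq\ell(u(x))-\ell(u(y)).
$$
Adding to $H(\nu)$ the relative entropy of $\pi$ with respect to $\nu$, we get
$$
H(\nu)\leq\sum_x\vartheta_x(u(x)-\rho)=\frac1{2n}\sum_{x,y}(\vartheta_x-\vartheta_y)(u(x)-u(y)).
$$
The last two displays imply \eqref{eq:logit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
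\emph{Lower bound.} Given a profile $u_0$, let $\nu_0$ be the law which Lemma \ref{le:prof} associates with $(u_0+\rho)/2$. Then $\nu_t$ has profile $(u_t+\rho)/2$. For an integer $r$ and $t=r\tmic$, Lemma \ref{le:cvx}(4) gives
$$
\cF(u_t)\leq8\,\cF\big(\tfrac{u_t+\rho}2\big)\leq8H(\nu_t)\leq2^{3-r}H(\nu_0)\lesssim2^{-r}\cF(u_0).
$$
Hence $\tmac\lesssim\tmic$.

\emph{Upper bound for simple networks.} Let $T=r\tmac$ for an integer $r$. Linearising the definition of $\tmac$ along an eigenfunction of $\Delta$ gives $\lambda\tmac\geq\frac12\log2$.

To check \eqref{eq:spread}, take $S$ and $\delta$ as there, and put
$$
y_t:=1+\frac{P_t\one_S-|S|/n}{2\delta}.
$$
Since $\rho\leq\delta$, the function $\rho y_t$ is a profile, and it solves \eqref{eq:heat}. On $S$ we have $1\leq y_0\leq1/\delta$. Outside $S$ we use $\bA(y\,|\,1)\leq(y-1)^2$. This gives
$$
\sum_x\bA(y_0(x)\,|\,1)\leq\frac{2|S|}\delta\log\frac1\delta.
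$$
At the sites where $P_T\one_S\geq\sqrt\delta$, we have $y_T\geq P_T\one_S/(2\delta)\geq1/(2\sqrt\delta)$. As $\delta\leq10^{-3}$, at these sites
$$
\bA(y_T\,|\,1)\geq y_T(\log y_T-1)\geq\frac{P_T\one_S}{8\delta}\log\frac1\delta.
$$
The left hand side of \eqref{eq:spread} is therefore at most $2^{4-r}|S|$. For a large universal $r$, Theorem \ref{th:crit} applies, and iterating it gives $\tmic\lesssim\tmac$.

\emph{Upper bound for closed networks.} Replace each site $x$ by $K_x$ slots. Join the slots of distinct sites $x,y$ at rate $c_{xy}$, and two slots of the same site $x$ at rate $L/K_x$. This simple network projects onto the original one. Lifting a law uniformly preserves its entropy, so the time $\tmic$ of the simple network is at least that of the original one.

The walk on slots has generator $\Delta_0+L(\Pi-\mathrm{Id})$. Here $\Delta_0$ contains the jumps between sites, and $\Pi$ averages within each site. These operators commute, so the heat flow on slots is
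$$
u\mapsto(1-e^{-Lt})\,e^{t\Delta_0}\Pi u+e^{-Lt}e^{t\Delta_0}u,
$$
and $e^{t\Delta_0}\Pi u$ solves \eqref{eq:heat}. Take $t=2\tmac$, and $L$ such that $e^{-Lt}\leq1/4$. By convexity, this flow at least halves the free energy, and the simple case applies.

\emph{Upper bound for open networks.} Replace the reservoirs by a new site $*$ of capacity $N$, with $c_{x*}=d_x/N$. Consider the closed network with $\lfloor\rho(n+N)\rfloor$ particles, whose density $\rho_N\leq1/2$ tends to $\rho$. For large $N$, its configurations are identified with their restrictions to $V$. Its generator and reversible law converge to those of the open network as $N\to\infty$. It is thus enough to show that, for large $N$, its heat flow halves the free energy by time $t=2\tmac$.

A profile $u$ of this closed network is determined by $w:=(u-\rho_N)|_V$, since $u(*)-\rho_N=-\sum_xK_xw(x)/N$. The site $*$ contributes $O(|w|^2/N)$ to the free energy, with a constant depending on the fixed open network. The vector $w$ evolves by a linear map, which converges to the map $\mathcal{L}:u_0-\rho\mapsto u_t-\rho$ of the open network.

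Suppose that halving fails along a sequence $w_N\neq0$, which we may assume converges to some $w$. If $w\neq0$, then $\cF(\rho+\mathcal{L}w)\geq\frac12\cF(\rho+w)$. If $w=0$, any limit point $\bar w$ of $w_N/|w_N|$ satisfies
$$
\sum_xK_x(\mathcal{L}\bar w)(x)^2\geq\frac12\sum_xK_x\bar w(x)^2.
$$
The first case contradicts $\cF(u_t)\leq\frac14\cF(u_0)$, and the second contradicts its linearisation at $\rho$.
\end{proof}

\begin{rem}[a characterisation by sets]\label{rm:sets}
For simple networks, the proof shows that
$$
\tmic\asymp\inf\{T\geq1/\lambda:\ \text{small sets spread by time }T\}.
$$
\end{rem}

\begin{xpl}[expanders of any degree]
Take a $D$-regular graph with $D\geq3$ and rate $1/D$ on each edge. Assume that the non-trivial eigenvalues of its transition matrix $\mathsf P$ are at most $D^{-1/20}$ in modulus, as for non-bipartite Ramanujan graphs. Then, for all $k\leq n/2$,
$$
\tmic\asymp1+\frac{\log(n/k)}{\log D}.
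$$
Indeed, for $S$ and $\delta$ as in \eqref{eq:spread},
$$
\sum_x(\mathsf P^r\one_S(x)-\sqrt\delta)_+\leq\delta^{-1/2}\sum_x(\mathsf P^r\one_S(x)-|S|/n)^2\leq\rho^{-1/2}D^{-r/10}|S|.
$$
Averaging over a Poisson number $r$ of steps gives the upper bound, by Remark \ref{rm:sets}. Conversely, a walk started uniformly on $k$ sites gains Shannon entropy $O(1+t\log D)$ by time $t$. Together with $\tmac\gtrsim1/\lambda\geq1/2$, this gives the lower bound.

By comparison, a logarithmic Sobolev inequality for the process cannot give a time of smaller order than $\log(n/k)$, as one sees by testing it on a Dirac mass.
\end{xpl}

\section{Convexity estimates on the $A$ and $B$ transforms}

\begin{lem}\label{le:cvx}
The following statements hold for $y,z>0$.
\begin{enumerate}
\item The functions $\bB(y,z)$ and $(\sqrt y-\sqrt z)^2$ are jointly convex. The function $s\mapsto\bB(y+s,z+s)$ is non-increasing, and equals $\frac12\bB(y,z)$ at $s=\sqrt{yz}$.
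\item $y(\log y-1)\leq\bA(y\,|\,1)\lesssim(1+\log_+y)(\sqrt y-1)^2$, and $\bA(y\,|\,1)\leq y\log y$ for $y\geq1$.
\item $y\one_{y\geq2}\lesssim\bA(y\,|\,1)$ and $y\one_{y\geq4}\lesssim\bA(y\,|\,z)+\bA(z\,|\,1)$.
\item $\bA(y\,|\,z)\leq8\,\bA(\frac{y+z}2\,|\,z)$.
\item If $z\leq1/2$ and $z/2\leq y\leq3/4$, then $\bB(y,z)+\bB(1-y,1-z)\lesssim\bA(y\,|\,z)$.
\end{enumerate}
\end{lem}

\begin{proof}
Both functions in (1) have the form $z\varphi(y/z)$ with $\varphi$ convex. Increasing $s$ preserves the difference of the arguments and moves their ratio towards $1$. At $s=\sqrt{yz}$ this ratio is $\sqrt{y/z}$.

The explicit bounds in (2) follow from the definition of $\bA$. The remaining bound in (2) and the first bound in (3) follow by comparing the two sides near $0$, $1$ and $\infty$. For the second bound in (3), let $y\geq4$. If $y\geq2z$, then $y\lesssim\bA(y\,|\,z)$ by homogeneity. Otherwise $z>y/2\geq2$, and $y\lesssim\bA(z\,|\,1)$.

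For (4), we may take $z=1$. Taylor's formula gives
$$
\bA(1+w\,|\,1)=w^2\int_0^1\frac{1-s}{1+sw}\,ds.
$$
The integral is decreasing in $w$, and it lies in $[1/2,1]$ for $-1\leq w\leq0$. This proves (4).

For (5), the ratio $\bB(y,1)/\bA(y\,|\,1)$ is bounded on $[1/2,\infty)$, so $\bB(y,z)\lesssim\bA(y\,|\,z)$. Finally, $\bB(1-y,1-z)\leq4(y-z)^2\leq8\bA(y\,|\,z)$, because $\Phi''\leq4$ on $[1/4,1]$ and $\Phi''\geq1$ on $(0,1]$.
\end{proof}

\end{document}
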